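\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\calclayout

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ques}[prop]{Question}
\newtheorem{exam}[prop]{Example}

\def\bA{{\mathbb A}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\sE{{\mathsf E}}
\def\sK{{\mathsf K}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\cX{{\mathcal X}}
\def\cZ{{\mathcal Z}}
\def\Bp{\mathbf{B}_{+}}
\def\Fr{\mathrm{Fr}}
\def\rk{\operatorname{rk}}
\def\ord{\operatorname{ord}}
\def\dv{\operatorname{div}}
\def\dlog{\operatorname{dlog}}
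\def\Spec{\operatorname{Spec}}

\title[Fujita invariants in positive characteristic]{Fujita invariants of subvarieties\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The conjecture of Batyrev and Manin requires that the subvarieties of a polarized uniruled variety $(X,L)$ whose Fujita invariant exceeds $a(X,L)$ are not Zariski dense. This is known in characteristic zero and can fail in characteristic $p$. We prove that the union of these subvarieties is a proper closed subset whenever $p>C\cdot L^{\dim X}$, where $C$ depends only on the dimension and on a positive lower bound for $a(X,L)$. The linear dependence on the degree is optimal in every dimension at least four. Closedness holds for all $p$ beyond a bound which is independent of the degree.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

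Let $X$ be a smooth projective variety over a global field and $L$ an ample divisor on $X$. In the conjectures of Batyrev and Manin \cite{BM90}, the number of rational points of height at most $B$ on a suitable open subset of $X$ is governed by $B^{a(X,L)}$, where
$$
a(X,L)=\min\{t\in\bR \mid K_X+tL \text{ is pseudo-effective}\}
$$
is the \emph{Fujita invariant}. A subvariety $Y$ with $a(Y,L)>a(X,L)$ is expected to have too many points. Thus the open subset should exist only if such subvarieties are not dense.

In characteristic zero this geometric requirement is met by every uniruled $X$. Lehmann, Tanimoto and Tschinkel proved it assuming a weak form of the Borisov--Alexeev--Borisov conjecture \cite[Theorem 1.3]{LTT}. Hacon and Jiang removed the assumption for big and semiample $L$ \cite{HJ17}, and Birkar's theorem \cite{Bir21} settled the case of big and nef $L$. The union of the subvarieties in question is in fact closed \cite{LT19}.

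In positive characteristic the statement fails for some weak del Pezzo surfaces \cite{BLRT}; see \cite{LT26} for the resulting conjectural picture over global function fields. Moreover, the proofs just mentioned do not carry over to large $p$ by spreading out. They apply resolution of singularities and the Minimal Model Program to subvarieties of arbitrarily large degree, and such subvarieties need not lift to characteristic zero even when $X$ does.

In this paper we determine, up to a constant factor, how large the characteristic has to be in terms of the degree. We work over an algebraically closed field $k$ of characteristic $p\ge0$. \emph{Every condition of the form $p>c$ is understood to hold when $p=0$.} Since our bounds are not invariant under scaling of $L$, we fix a normalization.

\begin{defi}
A big Cartier divisor $L$ on a projective variety $X$ is \emph{normalized} if there is a very ample divisor $A$ such that $A+mL$ is globally generated for all $m\ge 0$ and the base locus of $|L-A|$ is the augmented base locus $\Bp(L)$.
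\end{defi}

Very ample divisors are normalized, and every big and nef $\bQ$-divisor has a normalized multiple (Section~\ref{sect:polar}). For $t>0$ put
$$
V_t(X,L)=\Bp(L)\ \cup\bigcup_{Y\not\subset\Bp(L),\ a(Y,L)>t}Y,
$$
where $Y\subseteq X$ runs over subvarieties of positive dimension. For singular $Y$ the invariant $a(Y,L)$ is defined in Section~\ref{sect:basic}; it may be computed on a resolution whenever there is one. Our main result is:

\begin{theo}
\label{theo:main}
For every $n\ge1$ and $\epsilon>0$ there is a constant $C=C(n,\epsilon)$ with the following property. Let $X$ be a projective variety of dimension $n$ and $L$ a normalized divisor with $a(X,L)\ge\epsilon$. If
$$
p>C\cdot L^n,
$$
then $V_{a(X,L)}(X,L)$ is a proper closed subset of $X$.
\end{theo}

For $p=0$ this is the known theorem for big and nef divisors, and our proof does not use boundedness of Fano varieties. For $p>0$ the bound has the optimal order of growth: for each $n\ge4$ and each prime $p\ge n-1$ there is a smooth $X$ with a very ample $L$ such that
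$$
a(X,L)=1,\qquad L^n=2n(p+1),\qquad V_1(X,L)=X
$$
(Example~\ref{exam:fermat}). In contrast, the degree plays no role for closedness:

\begin{theo}
\label{theo:closed}
For every $n\ge1$ and $\epsilon>0$ there are constants $p_0$ and $d$ with the following property. Suppose that $p>p_0$, that $X$ is a projective variety of dimension $n$, and that $L$ is normalized. Then $V_t(X,L)$ is closed for every $t\ge\epsilon$. It is the union of $\Bp(L)$ and of the subvarieties $F\not\subset\Bp(L)$ with $a(F,L)>t$ and $L^{\dim F}\cdot F\le d$.
\end{theo}

Neither theorem assumes that $X$ lifts to characteristic zero, or any form of resolution or of the Minimal Model Program in characteristic $p$. The constants come from a compactness argument and are not explicit. We do not know whether closedness persists for $p\le p_0$.

The proof has three parts. First, if $a(Y,L)>t$ and $p$ is large in terms of $\dim Y$ and $t$ only, then $Y$ has a separable fibration whose fibers have bounded degree. This is a version in characteristic $p$ of the algebraicity theorems for positive foliations of Bogomolov--McQuillan \cite{BMc16}, Bost \cite{Bos01} and Campana--P\u aun \cite{CP19}. Second, such a fibration is induced from a universal family in characteristic zero, even though its base need not lift. Weak positivity for the universal family shows that the fibers of a maximal bounded fibration compute $a(Y,L)$. This reduces the problem to bounded families, as in \cite{LTT} and \cite{HJ17}. Third, when $p$ is large compared to $L^n$, a bounded family covering $X$ can be replaced by one that covers it separably. Here we adapt the flecnode argument of Monge, Cayley and Salmon; for curves of bounded degree on surfaces, compare Guth and Zahl \cite{GZ18}.

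\

The paper is organized as follows. Section~\ref{sect:prelim} fixes notation and states the results we use from characteristic zero. In Section~\ref{sect:fibrations} we construct fibrations of bounded degree, and in Section~\ref{sect:aconstants} we compute Fujita invariants on their fibers. Theorems~\ref{theo:main} and~\ref{theo:closed} are proved in Section~\ref{sect:exceptional}. Section~\ref{sect:examples} contains examples.

\section{Preliminaries}
\label{sect:prelim}

\subsection{Basic definitions}
\label{sect:basic}

A \emph{function field} is a finitely generated extension $\sK$ of $k$, and a \emph{model} of $\sK$ is a normal projective variety with this function field. Divisorial valuations have value group $\bZ$. A \emph{b-divisor} $D$ assigns a rational number $D_v$ to each divisorial valuation $v$, in such a way that on each model we obtain a Weil $\bQ$-divisor, the trace of $D$. We use the following examples:
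\begin{itemize}
\item the b-divisor determined by a $\bQ$-Cartier divisor on a projective variety with function field $\sK$;
\item the canonical b-divisor $K_{\sK}:v\mapsto\ord_v\omega$ of a nonzero top form $\omega$;
\item for a finite set $P\subset\sK^\times$ containing $1$, the b-divisor
$$
[P]:v\mapsto-\min_{x\in P}v(x).
$$
It is the pullback of a hyperplane by the rational map defined by $P$.
\end{itemize}

A divisor or b-divisor $D$ is \emph{$\bQ$-effective} if $D+\frac1\ell\dv g\ge0$ for some $g\in\sK^\times$ and $\ell\ge1$. A Weil $\bQ$-divisor $D$ on a model is \emph{pseudo-effective} if $D+H$ is $\bQ$-effective for every ample $\bQ$-divisor $H$. A b-divisor is pseudo-effective if all its traces are. For a projective variety $Y$ with function field $\sK$ and a big divisor $L$, we set
$$
a(Y,L)=\inf\{t\in\bQ\mid K_{\sK}+tL\text{ is pseudo-effective}\}.
$$
On a smooth variety regular top forms stay regular on higher models. Hence this is the usual invariant of any resolution of $Y$. Over a nonclosed field, $a(Y,L)$ refers to the base change to an algebraic closure.

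Let $\pi$ denote an inclusion $\sE\subset\sK$ of function fields. By Abhyankar's inequality, a divisorial valuation $v$ of $\sK$ is either trivial on $\sE$, or restricts to $ew$ with $w$ divisorial and $e\ge1$. We call $v$ \emph{horizontal} or \emph{vertical} accordingly, and put $(\pi^*D)_v=0$ or $(\pi^*D)_v=eD_w$.

\begin{lemm}
\label{lemm:basic}
Let $\sE\subset\sK$ be function fields.
\begin{enumerate}
\item If $D$ is pseudo-effective on $\sE$, then so is $\pi^*D$.
\item If $\sK/\sE$ is finite separable and $\omega$ is a top form of $\sE$, then $\ord_v\omega\ge e\ord_w\omega$. If $p>[\sK:\sE]$, then $\ord_v\omega+1=e(\ord_w\omega+1)$.
\item Suppose that $\sK=\sE(F)$ with $F$ smooth, projective and geometrically integral over $\sE$, and that the horizontal part of a b-divisor $L$ comes from a Cartier divisor on $F$. If $K_\sK+tL$ is pseudo-effective, then so is $K_F+tL$.
\end{enumerate}
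\end{lemm}

\begin{proof}
(1) Fix models $Y$ of $\sK$ and $W$ of $\sE$. By generic flatness, all but finitely many vertical prime divisors of $Y$ restrict to prime divisors of $W$. After replacing $W$ by a higher model, all of them do. If $H$ is ample on $W$, the trace of $\pi^*D+\delta\pi^*H$ on $Y$ is then $\bQ$-effective for all rational $\delta>0$.

(2) Regular forms pull back to regular forms. The equality is the Hurwitz formula for tame ramification.

(3) Take a model of $\sK$ having $F$ as the generic fiber of a morphism, and restrict to $F$.
\end{proof}

Recall that $\sK/\sE$ is \emph{regular} if it is separable and $\sE$ is algebraically closed in $\sK$. If $Q\subset\sK$ is a finite set, its \emph{locus over $\sE$} is the closure over $\sE$ of the corresponding point of affine space. For regular $\sK/\sE$ it is geometrically integral. Degrees of affine varieties are those of their projective closures.

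\subsection{Polarizations}
\label{sect:polar}

Let $L_0$ be a big and nef Cartier divisor. By Fujita vanishing and Castelnuovo--Mumford regularity, there is a very ample $A_0$ whose sum with any nef Cartier divisor is globally generated. For large $m$ and sufficiently divisible $j$, the base locus of $|j(mL_0-A_0)|$ is $\Bp(L_0)$. Thus $jmL_0$ is normalized, with $A=jA_0$.

We call $(Y,A,L)$ a \emph{triple} if $Y$ is a projective variety, $A$ is very ample, $L$ is Cartier, $A+mL$ is globally generated for all $m\ge0$, and $L-A$ has a nonzero section. Then $L$ is big and nef. A normalized divisor on $X$ gives a triple on every subvariety $Y\not\subset\Bp(L)$. The \emph{degree} of a subvariety will mean its $(A+L)$-degree, which bounds its degrees with respect to $A$ and $L$.

We encode a triple of dimension $n$ by rational functions. Choose a nonzero section $\sigma$ of $L-A$ and general sections $s_0,\dots,s_{n+1}$ of $A$. Represent $A$ by $\dv s_0$ and $L$ by $\dv\sigma s_0$, and view sections as rational functions. Put $P=\{s_j/s_0\}$. Let $Q$ consist of $P\cdot P$ and $n+1$ general sections of $A+L$. Given $m$, let $R$ consist of $1$ and $n+1$ general sections of $A+mL$. Then $P$ generates $k(Y)$, and
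\begin{equation}
\label{eqn:PQR}
1\in P,\quad P\cdot P\subset Q,\quad [P]=A,\quad [Q]=A+L,\quad [R]=A+mL.
\end{equation}
We regard $P,Q,R$ as tuples, whose lengths depend only on $n$.

\subsection{Results in characteristic zero}

In this subsection $p=0$. The first statement is a standard consequence of \cite{BCHM}.

\begin{theo}
\label{theo:bchm}
Let $F$ be smooth and projective and let $L$ be big and nef.
\begin{enumerate}
\item If $t>0$ is rational and $a(F,L)\le t$, then $K_F+tL$ is $\bQ$-effective.
\item If $a=a(F,L)>0$, then $a$ is rational, and there is a dominant family of curves $C$ with $(K_F+aL)\cdot C=0<L\cdot C$.
\end{enumerate}
\end{theo}

For the curves, pass to a minimal model on which $K_F+aL$ is semiample, as in \cite[Theorem 2.3]{LTT}. Then take general complete intersection curves in general fibers of the associated fibration.

\begin{theo}[{\cite[Theorem 0.3 and Lemma 6.1]{AK00}}]
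\label{theo:AK}
Consider a morphism of projective varieties with geometrically integral generic fiber. After a projective alteration of the base and a projective modification of the main component of the base change, it becomes a \emph{weakly semistable} morphism $f:\cU\to S$. This means that $S$ is smooth, $f$ is flat with reduced fibers, and $f$ is toroidal for toroidal structures $S^\circ\subset S$ and $f^{-1}(S^\circ)\subset\cU$. The variety $\cU$ is Gorenstein.
\end{theo}

Such an $f$ is smooth over $S^\circ$. Since the boundary of $S$ pulls back to the reduced boundary of $\cU$, the sheaf $\omega_{\cU/S}$ is the determinant of the bundle of relative logarithmic differentials.

\begin{theo}[{\cite[Theorem 4.13]{Cam04}, \cite[Theorem 1.1]{Fuj17}}]
\label{theo:WP}
Let $(Z,\Delta)$ be a projective log canonical pair, $g:Z\to S$ a surjection onto a smooth projective variety, and $\ell(K_Z+\Delta)$ Cartier. Then $\cE=g_*\cO(\ell(K_{Z/S}+\Delta))$ is weakly positive: for $H$ ample and $b\ge1$ there is a $\gamma\ge1$ such that $(\mathrm{Sym}^{b\gamma}\cE)^{\vee\vee}(\gamma H)$ is generically generated by global sections.
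\end{theo}

\subsection{Ultraproducts}

Fix a nonprincipal ultrafilter on the positive integers; ``almost all $i$'' refers to it. All our sequences of fields $\sE_i$ have characteristic $p_i>i$, so their ultraproducts $\sE^*$ have characteristic zero.

Finitely presented data $Z$ over $\sE^*$ are defined over a finitely generated subring $\Lambda$, and the inclusion of $\Lambda$ is represented by homomorphisms $\Lambda\to\sE_i$. Base change gives data $Z_i$ over $\sE_i$, the \emph{spreads} of $Z$. A property valid over a dense open subset of $\Spec\Lambda$ holds for almost all $Z_i$. This covers smoothness, geometric integrality, birationality, intersection numbers, and the formation of global sections.

Conversely, a sequence of $\sE_i$-points of a scheme of finite type over $\bZ$ comes from an $\sE^*$-point. This applies to polynomials of bounded degree and to field extensions of bounded degree. It also applies to geometrically integral subvarieties of $\bP^N$ of bounded degree, which have finitely many Hilbert polynomials over all fields together \cite[Corollaire 6.11]{Kle71}. We call the resulting object the \emph{limit} of the sequence.

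\begin{lemm}
\label{lemm:limit}
Let $F$ be smooth, projective and geometrically integral over $\sE^*$, and let $L$ be a divisor whose spreads are big and nef. Then $L$ is big and nef, and:
\begin{enumerate}
\item if $t>0$ is rational and $a(F,L)\le t$, then $K_{F_i}+tL_i$ is $\bQ$-effective for almost all $i$;
\item if $a(F,L)>0$, then it is rational, and equals the Fujita invariant of all fibers over a dense open subset of $\Spec\Lambda$. In particular $a(F_i,L_i)=a(F,L)$ for almost all $i$.
\end{enumerate}
\end{lemm}

\begin{proof}
Curves and intersection numbers spread, so $L$ is big and nef. The effective divisors and the family of curves in Theorem~\ref{theo:bchm} also spread, after a finite extension of the field of definition.
\end{proof}

\section{Fibrations of bounded degree}
\label{sect:fibrations}

This section is devoted to the following statement.

\begin{theo}
\label{theo:fibration}
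For $n\ge1$ and rational $t>0$ there are constants $p_1$ and $m$ with the following property. Suppose $p>p_1$. Let $\sK$ be a function field of transcendence degree $n$, generated by a finite set $Q\ni1$. If $K_\sK+t[Q]$ is not pseudo-effective, then there is a field $k\subset\sE\subsetneq\sK$ such that $\sK/\sE$ is regular and the locus of $Q$ over $\sE$ has degree at most $m$.
\end{theo}

\subsection{Slopes}

Choose a model $Y$ on which $Q$ defines a morphism, with $M=[Q]$, such that $K_Y+tM$ is not pseudo-effective. For an ample divisor $H$, the function
$$
D\longmapsto\inf\{s\in\bQ\mid sH-D\text{ is $\bQ$-effective}\}
$$
is sublinear on $\mathrm{Cl}(Y)_\bQ$ and positive at $-(K_Y+tM)$. By the Hahn--Banach theorem there is a linear map $\deg:\mathrm{Cl}(Y)_\bQ\to\bR$ which is nonnegative on effective divisors and negative on $K_Y+tM$. It is positive on big divisors, so we may assume
$$
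\deg M=1,\qquad \deg K_Y<-t.
$$

In this section sheaves are torsion free, and we ignore closed subsets of codimension two. Define slopes by $\mu(\cE)=\deg(\det\cE)/\rk\cE$. Harder--Narasimhan filtrations exist, by the argument used for movable classes in \cite{GKP16}. Indeed, the slopes of subsheaves of $\cE$ are bounded above, since $\cE$ embeds in a sum of line bundles. Take the largest rank in which their supremum is approached. If two saturated subsheaves of this rank have slope close enough to the supremum, so does their sum, and therefore they coincide. Thus the supremum is attained.

Let $\Fr$ be the absolute Frobenius and put
$$
\hat\mu(\cE)=\inf_{e\ge0}\ p^{-e}\mu_{\min}(\Fr^{e*}\cE),
$$
with $\hat\mu=\mu_{\min}$ if $p=0$. A lower bound for $\hat\mu$ is inherited by quotients, saturations and extensions. The next two lemmas are well known for ordinary polarizations; see \cite{SB98}, \cite{Lan04} for the first and \cite{RR84} for the second. We check that the proofs apply to our degree function.

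\begin{lemm}
\label{lemm:frobenius}
If $p\neq0$, then $\hat\mu(\cE)\ge\mu_{\min}(\cE)-2n\rk\cE/(p-1)$.
\end{lemm}

\begin{proof}
Choose $x_1,\dots,x_n\in Q$ with independent differentials. Each $dx_j$ is a section of $\Omega_Y(2M)$. By Cramer's rule the dual vector fields $\partial_j$ are sections of $T_Y(G)$, where $G=K_Y+2(n-1)M$ has degree less than $2n$.

Let $\cE'\subset\Fr^*\cE$ be the last step of the Harder--Narasimhan filtration at which the slope drops by more than $2n$, or $\cE'=0$ if there is none. The canonical connection and the $\partial_j$ give linear maps $\cE'\to(\Fr^*\cE/\cE')(G)$, which vanish for slope reasons. By Cartier descent, $\Fr^*\cE/\cE'$ is the pullback of a quotient of $\cE$. Hence
$$
p\,\mu_{\min}(\cE)\le\mu(\Fr^*\cE/\cE')\le\mu_{\min}(\Fr^*\cE)+2n\rk\cE .
$$
Now iterate.
\end{proof}

\begin{lemm}
\label{lemm:tensor}
If $\hat\mu(\cE)\ge c$, then $\hat\mu(\cE^{\otimes w})\ge wc$ for all $w\ge1$.
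\end{lemm}

\begin{proof}
Taking determinants of quotients and Frobenius pullbacks, we reduce to showing that $\deg\cL\ge wc$ for every nonzero map $\varphi:\cE^{\otimes w}\to\cL$ with $\rk\cL=1$.

View $\varphi$ at the generic point as a vector in a representation of the special linear group. If it is unstable, take Kempf's destabilizing flag \cite{Kem78}; otherwise take the trivial flag. The flag is defined over the perfect closure of $\sK$. So after a Frobenius pullback it is given by saturated subsheaves $0=\cE_0\subset\dots\subset\cE_l=\cE$.

By \cite[Proposition 1.12]{RR84}, there is a homogeneous polynomial $\Phi$ over $k$, of degree $D>0$, which does not vanish at the leading term of $\varphi$ and is semi-invariant for the Levi subgroup, with character a positive multiple of the dual of Kempf's one-parameter subgroup. In the semistable case take for $\Phi$ an invariant. Evaluating $\Phi$ in local bases adapted to the flag gives a nonzero map
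$$
\bigotimes_j\det(\cE_j/\cE_{j-1})^{\otimes m_j}\longrightarrow\cL^{\otimes D},
$$
with $m_1\le\dots\le m_l$ and $\sum m_j\rk(\cE_j/\cE_{j-1})=Dw$. We have $m_1\ge0$, since $\Phi$ lies in a polynomial representation of the Levi subgroup of the general linear group. With $m_0=0$,
$$
D\deg\cL\ge\sum_j(m_j-m_{j-1})\deg(\cE/\cE_{j-1})\ge cDw. \qedhere
$$
\end{proof}

Put $c=t/(2n)$ and assume $p>1+4n^3/t$. The maximal destabilizing subsheaf of $T_Y$ has slope greater than $t/n$, so it has $\hat\mu\ge c$ by Lemma~\ref{lemm:frobenius}. Let $\cF\subset T_Y$ be a saturated subsheaf with $\hat\mu(\cF)\ge c$, of maximal rank $r\ge1$.

The sheaf $\cF$ is closed under the Lie bracket. Otherwise the image of the bracket $\cF\otimes\cF\to T_Y/\cF$ would have $\hat\mu\ge2c$ by Lemma~\ref{lemm:tensor}, and its preimage in $T_Y$ would contradict the choice of $r$.

\subsection{First integrals}

Choose $m$, depending only on $n$ and $t$, such that
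\begin{equation}
\label{eqn:m}
2(2m/c+1)^j<\binom{m+j+1}{j+1}\qquad\text{for }1\le j\le n,
\end{equation}
and put $h=2m(2m/c+1)^n$. Write $(z)_\infty$ for the polar divisor on $Y$ of $z\in\sK$.

\begin{prop}
\label{prop:integrals}
Suppose also that $p>m$. There is a finite set $Z\subset\sK$ such that:
\begin{enumerate}
\item $\deg(z)_\infty\le h$ for all $z\in Z$;
\item any $r+1$ elements of the $k$-span of $Q$ satisfy a nonzero polynomial equation of degree at most $m$ over $k(Z)$;
\item the derivations of $\sK$ over $k(Z)$ are the rational sections of $\cF$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W\subset\sK$ be the $k$-span of the monomials of degree at most $m$ in $Q$, with basis $\{f_\nu\}$. For $j\ge0$ let $I_j\subset\sK\otimes_kW$ consist of the elements $\sum a_\nu\otimes f_\nu$ such that
$$
\sum_\nu a_\nu\,\xi_1\cdots\xi_l(f_\nu)=0
$$
for all $0\le l\le j$ and all rational sections $\xi_1,\dots,\xi_l$ of $\cF$. Put $I_{-1}=\sK\otimes W$ and $I=\bigcap I_j$. Let $\cI_j$ and $\cI$ be the corresponding saturated subsheaves of $\cO_Y\otimes W$.

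On $I_{j-1}$ the expression with $l=j$ is $\sK$-multilinear and symmetric in the $\xi$'s. Multiplying all $f_\nu$ by one nonzero function does not change the spaces $I_j$, and multiplies this expression by that function. Since the $f_\nu$ are sections of $mM$, we obtain injections
$$
\cI_{j-1}/\cI_j\hookrightarrow(\mathrm{Sym}^j\cF)^\vee(mM)\subset(\cF^{\otimes j})^\vee(mM).
$$
Let $\rho_j$ be the rank of the left side and $\rho=\sum\rho_j$. The sheaf $\cQ=(\cO_Y\otimes W)/\cI$ has rank $\rho$ and is globally generated. By Lemma~\ref{lemm:tensor},
$$
0\le\deg\cQ\le\sum_j\rho_j(m-jc)\le m\rho.
$$
It follows that the indices $j>2m/c$ contribute at most $\rho/2$ to $\rho$. Therefore
$$
\rho\le2\sum_{j\le 2m/c}\rk\mathrm{Sym}^j\cF\le2(2m/c+1)^r,\qquad\deg\cQ\le h.
$$

Let $Z$ be the set of coefficients of the reduced echelon basis of $I$. Each is a ratio of two sections of $\det\cQ$, which gives (1). The condition with $l=0$ shows that the $k(Z)$-span of $W$ in $\sK$ has dimension at most $\rho$. Together with \eqref{eqn:m}, this gives (2).

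Differentiating the defining equations shows that $I$ is stable under the action of $\cF$ on coefficients. The derivative of a vector of the echelon basis has zero entries in all pivot positions, so it is zero. Hence $\cF$ kills $Z$.

If $\dim\Omega_{\sK/k(Z)}>r$, choose $r+1$ elements of $Q$ with independent differentials over $k(Z)$, and a relation among them of least degree. Its partial derivatives are again relations, so they vanish identically. This is impossible, because the degree is at most $m$ and $p>m$. This proves (3).
\end{proof}

\subsection{Algebraicity}

Put $s=n-r$. Choose $z_1,\dots,z_s\in Z$ with independent differentials, and let $\sE_1=k(z_1,\dots,z_s)$. Then $\sK/\sE_1$ is separable, $\Omega_{\sK/\sE_1}$ is the generic fiber of $\cF^\vee$, and every $z\in Z$ has $dz=0$ in $\Omega_{\sK/\sE_1}$. When $p=0$ this says that $z$ is algebraic over $\sE_1$. When $p\ne0$ it only says that $z\in\sK^p\sE_1$, and we need the bound on the poles.

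\begin{prop}
\label{prop:algebraic}
Suppose also that $p>1+(2h+2n+2nh)/c$. Then every $z\in Z$ is algebraic over $\sE_1$.
\end{prop}

\begin{proof}
Assume that $p\ne0$ and that $z$ is transcendental over $\sE_1$. Put $\sK_e=\sK^{p^e}\sE_1$. Then $[\sK:\sK_e]=p^{re}$, whereas $[\sK:\sK_e(z)]=O(p^{(r-1)e})$. So there is an $e\ge1$ with $z\in\sK_e\setminus\sK_{e+1}$. Since $\sK_{e+1}=\sK_e^p\sE_1$, the differential $d_ez\in\Omega_{\sK_e/\sE_1}$ is nonzero.

By separability, $\sK^{p^j}$ and $\sE_1$ are linearly disjoint over $\sE_1^{p^j}$. This gives identifications
$$
\sK\otimes_{\sK_j}\Omega_{\sK_j/\sE_1}=\Fr^{j*}\Omega_{\sK/\sE_1},
$$
under which $d_{j+1}(f^p)=\Fr^*(d_jf)$ for $f\in\sK_j$. Thus $d_ez$ is a rational section of $\Fr^{e*}\cF^\vee$. We estimate its poles.

Let $\mathcal N\subset\Omega_Y$ be the annihilator of $\cF$. The form $dz_1\wedge\dots\wedge dz_s$ is a section of $(\det\mathcal N)(2\sum(z_l)_\infty)$; let $B$ be its divisor of zeros. The differentials of $r$ suitable elements of $Q$ embed $\cF$ in $\cO(2M)^{r}$. Hence $\deg\mathcal N=\deg K_Y+\deg\cF\le2n$, and
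$$
\deg B\le2n+2nh.
$$

Fix a prime divisor of $Y$, with local ring $O$, uniformizer $\varpi$ and valuation $v$, and let $b$ be its coefficient in $B$. Replace $z_l$ by $1/z_l$ if it has a pole there. Then $z_l\in O$, and $dz_1\wedge\dots\wedge dz_s$ vanishes to order exactly $b$. Put $O_j=O\cap\sK_j$, and let $\Lambda_j$ be the $O$-span of $d_j(O_j)$. We claim that
\begin{equation}
\label{eqn:lattice}
\Lambda_{j+1}\subset\varpi^{-b}\,\Fr^*\Lambda_j .
\end{equation}

The extension of discrete valuation rings $O_j^p\subset O_{j+1}$ is finite, as $O$ is finite over $O^{p^{j+1}}$. It is purely inseparable of degree at most $p^s$, as $\sK_{j+1}=\sK_j^p(z_1,\dots,z_s)$. So it is generated by $s$ elements $u_1,\dots,u_s$: take lifts of a minimal set of generators of the residue extension, add a uniformizer if the ramification index exceeds $1$, and apply Nakayama's lemma.

In $\Omega_{O_{j+1}/k}$ write $dz_l\equiv\sum_\nu a_{l\nu}du_\nu$ modulo the span of $d(O_j^p)$. The elements of $d(O_j^p)$ vanish in $\Omega_{O/k}$. Taking the wedge product there shows that $v(\det(a_{l\nu}))\le b$. On the other hand, the $dz_l$ vanish in $\Omega_{\sK_{j+1}/\sE_1}$. By Cramer's rule, $\det(a_{l\nu})\,d_{j+1}u_\nu\in\Fr^*\Lambda_j$ for every $\nu$. This proves \eqref{eqn:lattice}.

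Since $\Lambda_0$ lies in the stalk of $\cF^\vee$, the elements of $\Lambda_e$ have poles of order at most $(1+p+\dots+p^{e-1})b$. Apply this to $z$ or $1/z$ at each prime divisor. We obtain a nonzero map
$$
d_ez:\Fr^{e*}\cF\longrightarrow\cO_Y\Big(2(z)_\infty+\frac{p^e-1}{p-1}B\Big).
$$
Comparing slopes and dividing by $p^e$ gives $c\le(2h+2n+2nh)/(p-1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:fibration}]
Let $p_1$ be the largest of the three bounds imposed on $p$, and let $\sE$ be the algebraic closure of $\sE_1$ in $\sK$. Then $\sK/\sE$ is regular of transcendence degree $r\ge1$, and $Z\subset\sE$. A general linear projection defined over $k$ maps the locus of $Q$ over $\sE$ birationally onto a hypersurface of the same degree in $\bA^{r+1}$. By Proposition~\ref{prop:integrals}(2), this degree is at most $m$.
\end{proof}

\section{$a$-constants of fibers}
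\label{sect:aconstants}

\subsection{Positivity in a universal family}

We need a strict form of weak positivity. It is obtained by Viehweg's method of fiber products \cite{Vie83}.

\begin{prop}
\label{prop:positivity}
Suppose that $p=0$ and that $f:\cU\to S$ is weakly semistable, with geometrically integral generic fiber. Let $\phi:\cU\to\mathbf P$ be a morphism to a projective variety which maps general fibers birationally onto their images, and assume that the induced map $S\dashrightarrow\mathrm{Chow}(\mathbf P)$ is generically finite onto its image. Let $M$ be the pullback of an ample $\bQ$-divisor on $\mathbf P$, and let $\Delta\ge0$ be a $\bQ$-Cartier divisor on $\cU$.

Assume that, after a field extension, the generic fiber has a smooth projective model $\widetilde F$ such that $\phi$ is a morphism on $\widetilde F$, the b-divisor of $\Delta$ comes from a divisor on $\widetilde F$, the pair $(\widetilde F,\Delta)$ is klt, and $K_{\widetilde F}+M+\Delta$ is $\bQ$-effective. Then, for $H$ ample on $S$,
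$$
K_{\cU/S}+M+\Delta-\delta f^*H
$$
is $\bQ$-effective for some rational $\delta>0$.
\end{prop}

\begin{proof}
Let $\cU^s$ be the $s$-fold fiber product over $S$. It is flat over $S$ with reduced Gorenstein fibers, and its generic fiber is smooth and integral. So it is a normal variety, and $K_{\cU^s/S}$ is the sum of the pullbacks of $K_{\cU/S}$. Write $M^{(s)}$ and $\Delta^{(s)}$ for the sums of the pullbacks of $M$ and $\Delta$, and $H$ for the pullback of $H$.

For large $s$, the images of only finitely many general fibers pass through $s$ general points of a given one. Thus $\cU^s\to\mathbf P^s$ is generically finite onto its image, and $M^{(s)}$ is big. Write $M^{(s)}\sim_\bQ\beta H+\Gamma$ with $\beta>0$ and $\Gamma\ge0$. On the generic fiber $\Gamma\sim_\bQ M^{(s)}$, so $\Gamma$ also comes from a divisor on $\widetilde F^s$. The pair $(\widetilde F^s,\Delta^{(s)})$ is klt. For a small rational $\lambda>0$ and a general effective $\Theta\sim_\bQ(1-\lambda)M^{(s)}$ with small coefficients, the divisor
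$$
\Delta_s=\Delta^{(s)}+\lambda\Gamma+\Theta\sim_\bQ M^{(s)}+\Delta^{(s)}-\lambda\beta H
$$
is still klt on $\widetilde F^s$.

Take a log resolution $Z\to\cU^s$. Let $\Delta_Z$ be the pullback of $\Delta_s$, with all coefficients greater than $1$ replaced by $1$. Let $\cE$ be the direct image on $S$ of $\cO(\ell(K_{Z/S}+\Delta_Z))$, for sufficiently divisible $\ell$. It is a subsheaf of the direct image of $\cO(\ell(K_{\cU^s/S}+\Delta_s))$. The two agree generically. Indeed, consider an $\ell$-canonical form on the generic fiber with poles at most $\ell\Delta_s$. Along a divisorial valuation $v$ its pole has order at most $\ell v(\Delta_s)$ by smoothness, and less than $\ell$ because $(\widetilde F^s,\Delta_s)$ is klt.

By assumption, $\ell(K_{\cU/S}+M+\Delta)$ has a nonzero section $\sigma$ on the generic fiber of $f$. Then $\sigma^{\boxtimes s}$ lies in the generic fiber of $\cE$ and does not vanish identically on the diagonal.

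Choose $b$ with $b\ell\lambda\beta>1$ and apply Theorem~\ref{theo:WP}. We get a section of $b\gamma\ell(K_{\cU^s/S}+\Delta_s)+\gamma H$ which does not vanish identically on the diagonal. It is defined at first away from a subset of codimension two in $S$, and extends since $\cU^s$ is normal and flat over $S$. Restricting to the diagonal, we find that
$$
s(K_{\cU/S}+M+\Delta)-\Big(\lambda\beta-\frac1{b\ell}\Big)f^*H
$$
is $\bQ$-effective.
\end{proof}

\subsection{Maximal bounded fibrations}

\begin{theo}
\label{theo:structure}
For $n\ge1$ and rational $t>0$ there are constants $p_0,d$ and a finite set $\Sigma\subset\bQ$ with the following property. Suppose $p>p_0$, and let $(Y,A,L)$ be a triple with $1\le\dim Y\le n$ and $a(Y,L)>t$. Then $a(Y,L)\in\Sigma$, and there is a separable rational fibration of $Y$ whose general fibers $F$ have positive dimension, have degree at most $d$, and satisfy $a(F,L)=a(Y,L)$.
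\end{theo}

\begin{proof}
We may assume $\dim Y=n$. If the theorem fails, choose for each $i$ a triple $(Y_i,A_i,L_i)$ over a field $k_i$ which is a counterexample for $p_0=d=i$ and $\Sigma=\{u/u'\mid 1\le u,u'\le i\}$. Let $\sK_i=k_i(Y_i)$, and choose $P_i,Q_i$ as in \eqref{eqn:PQR}. Assertions involving $i$ are meant for almost all $i$.

\medskip
\noindent\emph{Step 1: the fibers.}
Call a sequence of fields $k_i\subset\sE_i\subset\sK_i$ \emph{bounded} if $\sK_i/\sE_i$ is regular and the locus $F_i$ of $Q_i$ over $\sE_i$ has degree bounded independently of $i$. Choose a bounded sequence with $r=\dim F_i$ as large as possible. Since $[Q_i]\le2L_i$, the b-divisor $K_{\sK_i}+\frac t2[Q_i]$ is not pseudo-effective. So $r\ge1$ by Theorem~\ref{theo:fibration}.

Let $F^*$ be the limit of the $F_i$. A polynomial over $\sE^*$ which vanishes at $Q^*$ has spreads which vanish on $F_i$. Hence $F^*$ is the locus of $Q^*$, and $\sE^*(F^*)=\sE^*(Q^*)\subset\sK^*$. Take a smooth projective model $\widetilde F$ of $F^*$ on which $P^*$ and $Q^*$ define morphisms. On $\widetilde F$ put
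$$
A=[P^*],\qquad L=[Q^*]-[P^*],\qquad D=L-A\ge0 .
$$
The spread $\widetilde F_i$ is a smooth projective model of $\sK_i/\sE_i$. The spread of $L$ is the horizontal part of $L_i$, which is big and nef by \eqref{eqn:PQR}. Put
$$
a=\max\{t,\,a(\widetilde F,L)\}.
$$
By Lemma~\ref{lemm:limit} and Theorem~\ref{theo:bchm}, $a$ is rational and $K_{\widetilde F}+aL$ is $\bQ$-effective. We will show that
\begin{equation}
\label{eqn:goal}
K_{\sK_i}+aL_i\quad\text{is pseudo-effective.}
\end{equation}

This suffices. Indeed, it gives $t<a(Y_i,L_i)\le a$, so $a=a(\widetilde F,L)$. By Lemmas~\ref{lemm:limit}(2) and~\ref{lemm:basic}(3) we have $a=a(\widetilde F_i,L_i)\le a(Y_i,L_i)$. Thus $a(Y_i,L_i)=a$ is independent of $i$. The general fibers of the fibration defined by $\sE_i$ have bounded degree, and they have Fujita invariant $a$ by Lemma~\ref{lemm:limit}(2). This contradicts the choice of $Y_i$ for large $i$.

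If $r=n$, then \eqref{eqn:goal} follows from Lemma~\ref{lemm:limit}(1). So assume $r<n$.

\medskip
\noindent\emph{Step 2: a universal family.}
Choose $m$ so large that $(\widetilde F,3\theta D)$ is klt, where $\theta=a/(m+4)$. Choose $R_i$ as in \eqref{eqn:PQR} for this $m$. Then
\begin{equation}
\label{eqn:split}
aL_i=\theta\big([P_i]+[Q_i]+[R_i]\big)+3\theta\big([Q_i]-2[P_i]\big).
\end{equation}
The tuple $R_i$ consists of sections generating $A_i+mL_i$ on $\widetilde F_i$. Since global sections spread, $R^*$ lies in $H^0(\widetilde F,A+mL)\subset\sE^*(F^*)$, and it generates $A+mL$.

Let $\sE_0\subset\sE^*$ be the field of definition over $k^*$ of the locus of $(Q^*,R^*)$; it is generated by the ratios of the Chow coordinates. Choose a finite set $G\ni1$ of nonzero generators of $\sE_0/k^*$. Put $\sK_0=\sE_0(Q^*,R^*)$.

By Theorem~\ref{theo:AK}, there are a finite extension $\sE_0'/\sE_0$ and a weakly semistable morphism $f:\cU\to S$ over $k^*$, with function fields $\sE_0'\subset\sK_0'=\sK_0\otimes_{\sE_0}\sE_0'$. We may assume that $P^*,Q^*,R^*$ define morphisms on $\cU$ and that $G$ defines a morphism on $S$. Proposition~\ref{prop:positivity} applies to the product $\phi$ of the first three morphisms, with
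$$
M=\theta([P^*]+[Q^*]+[R^*]),\qquad\Delta=3\theta([Q^*]-2[P^*]).
$$
Here $\Delta$ is effective on all of $\cU$, since $P^*\cdot P^*\subset Q^*$.

Choose a transcendence basis $x_1,\dots,x_r\in Q^*$ of $\sK_0/\sE_0$, and represent $K_{\cU/S}$ by the divisor of $\omega=dx_1\wedge\dots\wedge dx_r$. We obtain $g\in\sK_0'^{\times}$, $\ell\ge1$ and a rational $\delta>0$ with
\begin{equation}
\label{eqn:universal}
\tfrac1\ell\dv g+\dv\omega+M+\Delta-\delta f^*[G]\ge0 .
\end{equation}

Let $\widetilde\cU\to\cU$ be a log resolution of the toroidal boundary which is an isomorphism over $S^\circ$. A local generator of $\omega_{\cU/S}$ lifts to a logarithmic $r$-form on $\cU$, and this pulls back to a logarithmic form on $\widetilde\cU$. Hence $\widetilde\cU$ has a finite affine cover such that, on each member, we have an identity of relative forms
\begin{equation}
\label{eqn:logform}
\omega=\varphi\sum_\nu b_\nu\,\dlog u_{\nu1}\wedge\dots\wedge\dlog u_{\nu r}.
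\end{equation}
Here $\varphi$ is a local equation of the pullback of $\dv\omega$, the $b_\nu$ are regular, and the $u_{\nu j}$ are invertible over $S^\circ$.

\medskip
\noindent\emph{Step 3: return to $\sK_i$.}
Let $\pi$ denote the inclusion $\sE_i\subset\sK_i$. We claim that the b-divisor
\begin{equation}
\label{eqn:relative}
K_{\sK_i}+aL_i-\pi^*\big(K_{\sE_i}+\delta[G_i]\big)
\end{equation}
is $\bQ$-effective.

A compositum of $\sE^*$ and $\sE_0'$ is the ultraproduct of extensions $\sE_i'/\sE_i$ of fixed degree, and $p_i$ exceeds this degree. Put $\sK_i'=\sK_i\otimes_{\sE_i}\sE_i'$. The inclusion of $\sK_0'$ in the ultraproduct of the $\sK_i'$ gives $\sK_i'$-points of the spreads $\widetilde\cU_i$, lying over $\sE_i'$-points of $S_i$. These points need not be generic, but they lie in the spread of any prescribed dense open set. So we can evaluate at them the finitely many functions of Step 2, and \eqref{eqn:logform} becomes an identity in $\Omega^r_{\sK_i'/\sE_i'}$. The form $\omega$ becomes a generator of $\Omega^r_{\sK_i/\sE_i}$. Represent $K_{\sE_i}$ by a top form $\eta$, and $K_{\sK_i}$ by $\omega\wedge\eta$.

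Let $v'$ be a divisorial valuation of $\sK_i'$, with restriction $\iota v$ to $\sK_i$. By properness our point extends to the valuation ring of $v'$, and the extension lands in a member of the affine cover. We show that
\begin{equation}
\label{eqn:compare}
\iota\,(K_{\sK_i}-\pi^*K_{\sE_i})_v\ge v'(\varphi).
\end{equation}

If $v$ is horizontal, then $\iota=1$ and the center of $v'$ lies over $S_i^\circ$. So the $u_{\nu j}$ are units at $v'$, and $\eta$ is regular at $v'$. Then \eqref{eqn:compare} follows from \eqref{eqn:logform}.

If $v$ is vertical, write $v|_{\sE_i}=ew$ and $v'|_{\sE_i'}=e'w'$. The form $\eta$ is a wedge product of logarithmic differentials times a function of $w'$-order $\ord_{w'}\eta+1$. A top wedge product of logarithmic differentials has at most a simple pole along any prime divisor. Therefore \eqref{eqn:logform} gives
$$
\ord_{v'}(\omega\wedge\eta)+1\ge v'(\varphi)+e'(\ord_{w'}\eta+1).
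$$
By Lemma~\ref{lemm:basic}(2), applied to $\sK_i'/\sK_i$ and $\sE_i'/\sE_i$, this reads
$$
\iota(\ord_v(\omega\wedge\eta)+1)\ge v'(\varphi)+\iota e(\ord_w\eta+1).
$$
As $e\ge1$, we get \eqref{eqn:compare}.

Now pull back the spread of \eqref{eqn:universal} to the valuation ring of $v'$. By \eqref{eqn:split},
$$
\tfrac1\ell v'(g)+v'(\varphi)+\iota\,\big(aL_i-\delta\pi^*[G_i]\big)_v\ge0 .
$$
In view of \eqref{eqn:compare}, the pullback of \eqref{eqn:relative} to $\sK_i'$ becomes effective after adding $\frac1\ell\dv g$. Taking the norm of $g$ to $\sK_i$ proves the claim.

\medskip
\noindent\emph{Step 4: the base.}
By Step 3 and Lemma~\ref{lemm:basic}(1), it remains to show that $K_{\sE_i}+\delta[G_i]$ is pseudo-effective.

First, $G_i$ generates $\sE_i$. Indeed, $F_i$ is defined over $k_i(G_i)$. So $\sK_i=k_i(Q_i)$ is the function field of a geometrically integral variety of dimension $r$ over $k_i(G_i)$. Thus $\sE_i$ is algebraic over $k_i(G_i)$, and this field is algebraically closed in $\sK_i$.

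Suppose that $K_{\sE_i}+\delta[G_i]$ is not pseudo-effective. Since $\delta$ does not depend on $i$, Theorem~\ref{theo:fibration} gives fields $\sE_i''\subsetneq\sE_i$ such that $\sE_i/\sE_i''$ is regular and the locus $W_i$ of $G_i$ over $\sE_i''$ has bounded degree.

Let $\mathcal V$ be the locus of $(G,Q^*)$ over $k^*$, and let $N$ be the length of $Q^*$. The fiber of the spread $\mathcal V_i$ over the point $G_i$ is $F_i$. So the locus of $(G_i,Q_i)$ over $\sE_i''$ is a component of $\mathcal V_i\cap(W_i\times\bA^N)$. By B\'ezout's theorem it has bounded degree, and hence so does the locus of $Q_i$ over $\sE_i''$. As $\sK_i/\sE_i''$ is regular, the sequence $\sE_i''$ is bounded. This contradicts the maximality of $r$.
\end{proof}

\section{Properties of the exceptional set}
\label{sect:exceptional}

\subsection{Specialization}

The next lemma is an adjoint form of the lower semicontinuity of Kodaira dimension; compare \cite[Chapter VI]{Nak04}.

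\begin{lemm}
\label{lemm:special}
Let $O$ be a discrete valuation ring essentially of finite type over $\bQ$, and let $\cZ$ be flat and projective over $O$, with geometrically integral generic fiber $F$. Let $L$ be a Cartier divisor which is nef on the special fiber and big on a component $F_0$ of the geometric special fiber. If $t>0$ is rational and $a(F_0,L)\le t$, then $a(F,L)\le t$.
\end{lemm}

\begin{proof}
Note that $L$ is nef on $F$, and big by constancy of intersection numbers. We may replace $\Spec O$ by a smooth affine pointed curve over an algebraically closed field. Choose a resolution $\cX\to\cZ$ whose special fiber has a smooth component $S$ dominating $F_0$. Then $K_S+tL$ is pseudo-effective.

Let $H$ be the sum of $tL$ and an arbitrarily small ample $\bQ$-divisor. After shrinking the curve, $H$ is ample. It suffices to show that $K_\cX+H$ is pseudo-effective on the generic fiber.

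Suppose not. The divisor $S+H$ is $\bQ$-linearly equivalent to a big klt boundary. By \cite[Corollary 1.3.3]{BCHM}, a $(K_\cX+S+H)$-MMP over the curve ends with a Mori fiber space. Let $\cX'$ be the last model on which $S$ has a strict transform $S'$, and let $H'$ be the pushforward of $H$. Then $S'$ is covered by curves on which $K_{\cX'}+S'+H'$ is negative. Indeed, either $S'$ is contracted by the next step, or the Mori fibration maps it to a variety of smaller dimension.

On a common resolution, the pullback of $H'$ minus that of $H$ is effective and exceptional over $\cX'$, by the negativity lemma. Restrict to the strict transform of $S$ and push forward to the normalization $S^\nu$ of $S'$. This shows that $K_{S^\nu}+H'|_{S^\nu}$ is pseudo-effective. Since the different is effective, $(K_{\cX'}+S'+H')|_{S^\nu}$ is pseudo-effective as well, a contradiction.
\end{proof}

\begin{prop}
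\label{prop:special}
Fix $n$, $d$ and a rational $t>0$, and let $p$ be sufficiently large in terms of them. Let $L$ be normalized on a projective variety $X$ of dimension $n$. Let $\cZ\subset X\times T$ be a flat family over a variety $T$, whose general member is a subvariety of positive dimension and degree at most $d$. Suppose that some member has a component $F_0\not\subset\Bp(L)$ with $a(F_0,L)\le t$. Then the geometric generic member has a resolution $\widetilde F$ such that $K_{\widetilde F}+tL$ is $\bQ$-effective.
\end{prop}

\begin{proof}
Take a sequence of counterexamples with $p_i>i$. Restrict each family to a discrete valuation ring $O_i$ whose generic point maps to that of $T_i$ and whose closed point maps to the given point.

The images of the generic member under $|A_i|$ and $|A_i+L_i|$ have degree at most $d$. So they span linear spaces of dimension at most $N=d+n$. Taking the closures of these spaces over $O_i$, we embed the family in $\bP^N\times\bP^N$, with $L_i=\cO(-1,1)$.

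We may assume that the Hilbert polynomial is constant. The families then define a point of one Hilbert scheme with values in the ultraproduct $O^*$, a local domain with residue characteristic zero. Let $\xi$ and $\tau$ be the images of its generic and closed points. The universal family is geometrically integral over $\xi$, and $\cO(-1,1)$ is nef over $\tau$. The limit of the varieties $F_{0,i}$ gives a component of the geometric fiber over $\tau$ on which $\cO(-1,1)$ is big. Its Fujita invariant is at most $t$, by Lemma~\ref{lemm:limit}(2) applied to a resolution.

The specialization from $\xi$ to $\tau$ is realized by a discrete valuation ring essentially of finite type over $\bQ$. By Lemma~\ref{lemm:special}, the fiber over $\xi$ has Fujita invariant at most $t$. Now resolve this fiber and apply Lemma~\ref{lemm:limit}(1). The conclusion holds for almost all $i$, a contradiction.
\end{proof}

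\subsection{Closedness}
\label{sect:closedness}

\begin{proof}[Proof of Theorem~\ref{theo:closed}]
Choose a rational $0<\epsilon'<\epsilon$, and let $d$ and $\Sigma$ be given by Theorem~\ref{theo:structure} for $n$ and $\epsilon'$. The condition $a(Y,L)>t$ does not change if we replace $t$ by the largest element of $\Sigma\cup\{\epsilon'\}$ not exceeding it. So it is enough to treat finitely many rational values $t\ge\epsilon'$. Fix one.

Let $\cC\subset\mathrm{Hilb}(X)$ be the set of subvarieties $F\not\subset\Bp(L)$ of positive dimension and degree at most $d$ with $a(F,L)>t$. Its closure is projective, so the members of the closure sweep out a closed set $W\subset X$. By Theorem~\ref{theo:structure},
$$
V_t(X,L)\subset\Bp(L)\cup W.
$$

Let $T$ be an irreducible component of the closure of $\cC$. Its geometric generic member has no resolution $\widetilde F$ with $K_{\widetilde F}+tL$ $\bQ$-effective. Otherwise the same would hold for general members, whereas $\cC\cap T$ is dense in $T$. By Proposition~\ref{prop:special}, if $p$ is large then every component $F_0\not\subset\Bp(L)$ of every member of $T$ has $a(F_0,L)>t$. These members are flat limits of subvarieties, so $F_0$ has positive dimension and degree at most $d$. Hence $F_0\in\cC$, and
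$$
\Bp(L)\cup W\ \subset\ \Bp(L)\cup\bigcup_{F\in\cC}F\ \subset\ V_t(X,L). \qedhere
$$
\end{proof}

\subsection{Dominant families}

In characteristic zero, the general member of a dominant family has Fujita invariant at most $a(X,L)$ \cite[Proposition 4.1]{LTT}. That argument needs a separable evaluation map. The following proposition is the only place where the degree of $X$ enters.

\begin{prop}
\label{prop:proper}
For $n\ge1$ and rational $t>0$ there is a constant $C$ with the following property. If $X$ is a projective variety of dimension $n$, $L$ is normalized, $a(X,L)\le t$ and $p>C\cdot L^n$, then $V_t(X,L)\ne X$.
\end{prop}

\begin{proof}
Take counterexamples $(X_i,L_i)$ with $p_i>i\cdot L_i^n$. Let $\sK_i=k_i(X_i)$, and choose $P_i,Q_i$ as in \eqref{eqn:PQR}. Let $X_i^\circ\subset\bA^N$ be the locus of $Q_i$ over $k_i$, and write $y_1,\dots,y_N$ for the coordinates on $\bA^N$. The degree of $X_i^\circ$ is
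$$
e_i=(A_i+L_i)^n\le2^nL_i^n .
$$
Cones over general linear projections give polynomials $f_{i,1},\dots,f_{i,N-n}$ of degree at most $e_i$ which generate the ideal of $X_i^\circ$ at its generic point.

\medskip
\noindent\emph{Step 1: a universal family.}
Since $V_t(X_i,L_i)=X_i$, one of the families $T$ of Section~\ref{sect:closedness} dominates $X_i$. Let $F_i$ be its geometric generic member, defined over an algebraically closed field $\Omega_i$. The generic point of $F_i$ lies over that of $X_i$. So $Q_i$ maps $F_i$ birationally onto a subvariety of $\bA^N$ of degree at most $d$.

Let $\widetilde F$ be a smooth projective model of the limit, on which $P^*$ and $Q^*$ define morphisms, and put $L=[Q^*]-[P^*]$. By the property of $T$ noted above and Lemma~\ref{lemm:limit}(1), we have $a(\widetilde F,L)>t$.

Extend $\widetilde F$, with these morphisms, to a smooth projective family $\widetilde\cU\to\cT$ over the spectrum of a finitely generated $k^*$-subalgebra of $\Omega^*$. By Lemma~\ref{lemm:limit}(2), we may assume that all geometric fibers of this family, and of almost all its spreads, are integral with Fujita invariant greater than $t$. After shrinking $\cT$, choose a dense affine open set $\cU\subset\widetilde\cU$ such that:
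\begin{itemize}
\item $Q^*$ defines a locally closed embedding $\cU\to\cT\times\bA^N$, whose fibers have degree at most $d$;
\item some of the $y_l$ form \'etale coordinates on $\cU$ over $\cT$, with dual derivations $\partial_1,\dots,\partial_r$.
\end{itemize}

\medskip
\noindent\emph{Step 2: equations of contact.}
Consider the finitely generated $\sK^*$-algebra
$$
\Lambda=\cO(\cU)\otimes_{k^*[y]}\sK^*,
$$
where $y$ maps to $Q^*\subset\sK^*$. Its spread $\Lambda_i$ is the coordinate ring of the fiber of $\cU_i\to\bA^N$ over the generic point of $X_i^\circ$.

By the chain rule, for each multi-index $J$ and each polynomial $f(y)$,
$$
\partial^Jf=\sum_{|I|\le|J|}c_{J,I}\,\frac{\partial^{|I|}f}{\partial y^I},
$$
where $c_{J,I}\in\cO(\cU)$ does not depend on $f$. Thus, although the degrees of the $f_{i,l}$ may be unbounded, the images of $\partial^Jf_{i,l}$ in $\Lambda_i$ are the spreads of an element $g_{J,l}\in\Lambda$. Since $\Lambda$ is Noetherian, the ideal $\mathfrak a$ generated by all $g_{J,l}$ is generated by those with $|J|\le j$, for some $j$.

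All $\partial^Jf_{i,l}$ vanish at the generic point of $F_i$, so $\mathfrak a\ne\Lambda$. Hence $\mathfrak a$ has a zero over a finite extension of $\sK^*$. Spreading, we obtain finite \emph{separable} extensions $\sK_i'/\sK_i$ and points $z_i\in\cU_i(\sK_i')$ over the generic point of $X_i^\circ$, at which $\partial^Jf_{i,l}=0$ for $|J|\le j$.

\medskip
\noindent\emph{Step 3: contact implies containment.}
Let $O$ be the local ring of $\cU_i$ at the image of $z_i$. Let $\mathfrak b\subset O$ be the ideal generated by the $\partial^Jf_{i,l}$ with $|J|\le j$. The quotient of $O$ by the $f_{i,l}$ is a localization of $\Lambda_i$. Spreading the finitely many relations $g_{J,l}\in\mathfrak a$ with $|J|=j+1$, we see that $\mathfrak b$ is stable under $\partial_1,\dots,\partial_r$. So for almost all $i$, the derivatives $\partial^Jf_{i,l}$ of \emph{all} orders vanish at $z_i$.

Let $F_i'\subset\bA^N_{\sK_i'}$ be the fiber of $\cU_i\to\cT_i$ through $z_i$. The restriction of $f_{i,l}$ to $F_i'$ vanishes at $z_i$ to order at least $p_i$, and to infinite order if $p_i=0$. By B\'ezout's theorem, a nonzero restriction vanishes to order at most $de_i\le2^nd\,L_i^n$. So for large $i$ all the restrictions are zero. As $F_i'$ is irreducible and passes through the generic point of $X_i^\circ$, it is contained in $X_i^\circ$.

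\medskip
\noindent\emph{Step 4: a separable family.}
Fix such an $i$. The point $z_i$ extends to a morphism $T'\to\cU_i$ from a smooth variety with function field $\sK_i'$. The family $\cU'=\cU_i\times_{\cT_i}T'$ maps to $X_i^\circ$, and this map embeds each fiber. The family has a section which is generically \'etale over $X_i^\circ$. So $\cU'\to X_i^\circ$ is smooth at a general point of the section.

Restrict the family to a general smooth subvariety of $T'$ of dimension $n-r$ through the image of this point. The evaluation map becomes generically finite and separable. Since $K_{\sK_i}+tL_i$ is pseudo-effective, Lemma~\ref{lemm:basic} shows that the generic fiber of the corresponding restriction of $\widetilde\cU_i$ has Fujita invariant at most $t$. This contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $p_0$ be as in Theorem~\ref{theo:closed}, and let $\Sigma$ be the finite set in its proof. Take for $C$ the maximum of $p_0$ and of the constants of Proposition~\ref{prop:proper} for the positive $t\in\Sigma$. If $p>C\cdot L^n$, then $p>p_0$ and $a(X,L)\in\Sigma$. The set $V_{a(X,L)}(X,L)$ is closed by Theorem~\ref{theo:closed}, and proper by Proposition~\ref{prop:proper}.
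\end{proof}

\section{Examples}
\label{sect:examples}

\begin{exam}
Let $X$ be a smooth Fano complete intersection of dimension $n$, and $L$ the hyperplane class. Then $a(X,L)\ge1$ and $L^n\le2^n$. So for all $p$ beyond a bound depending only on $n$, the subvarieties with $a(Y,-K_X)>1$ fill a proper closed subset of every such $X$.
\end{exam}

The next example, based on the classical lines on Fermat hypersurfaces of degree $p+1$, shows that Theorem~\ref{theo:main} is optimal up to the value of $C$.

\begin{exam}
\label{exam:fermat}
Let $n\ge4$ and let $p\ge n-1$ be a prime. Consider the smooth hypersurface
$$
Z=\Big\{\sum_{j=0}^nx_j^{p+1}=0\Big\}\subset\bP^n .
$$
For $x\in Z$, the line through $x$ and $y$ lies on $Z$ exactly when
$$
\sum x_j^py_j=\sum x_jy_j^p=\sum y_j^{p+1}=0 .
$$
Since $n-1\ge3$, these three equations have a solution in any hyperplane missing $x$. Thus $Z$ is covered by lines.

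Put $X=Z\times\bP^1$ and $L=\cO(1,2)$. Then $L$ is very ample and $K_X=\cO(p-n,-2)$, so
$$
a(X,L)=1,\qquad L^n=2n(p+1).
$$
The lines in the fibers over $\bP^1$ cover $X$ and have Fujita invariant $2$. Hence $V_1(X,L)=X$. It follows that for $n\ge4$ and $\epsilon\le1$, the bound $C\cdot L^n$ in Theorem~\ref{theo:main} cannot be replaced by any function of the degree with sublinear growth.
\end{exam}

In this example the exceptional set is still closed. Our methods leave open:

\begin{ques}
Is $V_t(X,L)$ closed in every characteristic?
\end{ques}

\begin{thebibliography}{BCHM10}

\bibitem[AK00]{AK00}
D. Abramovich and K. Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. \textbf{139} (2000), 241--273.

\bibitem[BM90]{BM90}
V. V. Batyrev and Yu. I. Manin, \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. \textbf{286} (1990), 27--43.

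\bibitem[BLRT23]{BLRT}
R. Beheshti, B. Lehmann, E. Riedl, and S. Tanimoto, \emph{Rational curves on del Pezzo surfaces in positive characteristic}, Trans. Amer. Math. Soc. Ser. B \textbf{10} (2023), 407--451.

\bibitem[Bir21]{Bir21}
C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021), 347--405.

\bibitem[BCHM10]{BCHM}
C. Birkar, P. Cascini, C. D. Hacon, and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BMc16]{BMc16}
F. Bogomolov and M. McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation theory in algebraic geometry, Springer, 2016, 21--51.

\bibitem[Bos01]{Bos01}
J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

\bibitem[Cam04]{Cam04}
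F. Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier \textbf{54} (2004), 499--630.

\bibitem[CP19]{CP19}
F. Campana and M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019), 1--49.

\bibitem[Fuj17]{Fuj17}
O. Fujino, \emph{Notes on the weak positivity theorems}, Adv. Stud. Pure Math. \textbf{75} (2017), 73--118.

\bibitem[GKP16]{GKP16}
D. Greb, S. Kebekus, and T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016), 536--570.

\bibitem[GZ18]{GZ18}
L. Guth and J. Zahl, \emph{Algebraic curves, rich points, and doubly-ruled surfaces}, Amer. J. Math. \textbf{140} (2018), 1187--1229.

\bibitem[HJ17]{HJ17}
C. D. Hacon and C. Jiang, \emph{On Fujita invariants of subvarieties of a uniruled variety}, Algebr. Geom. \textbf{4} (2017), 304--310.

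\bibitem[Kem78]{Kem78}
G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978), 299--316.

\bibitem[Kle71]{Kle71}
S. Kleiman, \emph{Les th\'eor\`emes de finitude pour le foncteur de Picard}, SGA 6, Expos\'e XIII, Lecture Notes in Math. \textbf{225}, Springer, 1971.

\bibitem[Lan04]{Lan04}
A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004), 251--276.

\bibitem[LT19]{LT19}
B. Lehmann and S. Tanimoto, \emph{Geometric Manin's conjecture and rational curves}, Compos. Math. \textbf{155} (2019), 833--862.

\bibitem[LT26]{LT26}
B. Lehmann and S. Tanimoto, \emph{Geometric Manin's conjecture in characteristic $p$}, arXiv:2601.09227.

\bibitem[LTT18]{LTT}
B. Lehmann, S. Tanimoto, and Yu. Tschinkel, \emph{Balanced line bundles on Fano varieties}, J. Reine Angew. Math. \textbf{743} (2018), 91--131. Numbering refers to the preprint of September 2014.

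\bibitem[Nak04]{Nak04}
N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs \textbf{14}, 2004.

\bibitem[RR84]{RR84}
S. Ramanan and A. Ramanathan, \emph{Some remarks on the instability flag}, Tohoku Math. J. \textbf{36} (1984), 269--291.

\bibitem[SB98]{SB98}
N. I. Shepherd-Barron, \emph{Semi-stability and reduction mod $p$}, Topology \textbf{37} (1998), 659--664.

\bibitem[Vie83]{Vie83}
E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. \textbf{1} (1983), 329--353.

\end{thebibliography}

\end{document}
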